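\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\title{Derived Equivalence of Finite Posets\\ is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

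\begin{document}

\maketitle

\begin{abstract}
We prove that no algorithm decides whether two finite posets have derived equivalent incidence algebras.
This holds over every field, and already for posets of height at most $8$.
We encode presentations of groups in posets glued from a finite list of blocks.
Derived equivalences between these posets come from Dehn twists, and an obstruction comes from the Möbius function of the universal cover.
It follows that derived equivalence of finite-dimensional algebras is undecidable, and that no decidable set of moves on posets generates all derived equivalences.
\end{abstract}

\tableofcontents

\section*{Introduction}

A representation of a finite poset $X$ over a field $\kk$ is a commutative diagram of finite-dimensional vector spaces of shape $X$, or equivalently a module over the incidence algebra.
Two posets are \emph{derived equivalent} over $\kk$ when the bounded derived categories of their representations are equivalent as $\kk$-linear triangulated categories.
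Posets that look quite different can be derived equivalent, and this relation is often suspected behind numerical coincidences.

Our starting point is one such coincidence.
Chenevière \cite{cheneviere} proved that the alt-Tamari posets, which include the Tamari and the Dyck lattices, all have the same number of linear intervals of each height.
He conjectured that they are derived equivalent, extending a conjecture of Chapoton \cite{chapoton}.
Ladkani had proved the corresponding statements for posets of tilting modules and Cambrian lattices \cite{ladkani-tilting,ladkani-cluster}, using a move on posets called a flip-flop \cite{ladkani-universal}.
More recent examples can be found in \cite{goguet,pan}.

Such results are obtained one family at a time, and one would like a general criterion: a complete set of invariants, or a complete set of moves.
Ladkani pointed out that no algorithm was known to decide derived equivalence of posets \cite{ladkani-sheaves}.
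For gentle algebras, by comparison, there is a complete numerical invariant \cite{aps}.
We prove that for posets there is no such algorithm.
To our knowledge, the question was also open for finite-dimensional algebras in general.

Several of our ideas have earlier sources.
The categories that we use are topological Fukaya categories of surfaces \cite{dk,hkk}, with coefficients in a local system of categories as in \cite{ks}.
We need no result from that theory, but it suggested both the use of Dehn twists and, through \cite{ops}, the description of the Coxeter transformation.
The group theory is due to Mihailova \cite{mihailova} and to Adian, Rabin and Miller, see \cite{miller}.
Liberman and Teicher used Mihailova's groups in a similar spirit for Hurwitz equivalence \cite{lt}.
Coverings were applied to derived equivalences in \cite{asashiba,lemeur}.
Our lifting lemma combines the gradability of rigid complexes \cite{hzs,rouquier} with towers of infinite cyclic covers, as used by Howie \cite{howie}.

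The two main new steps are the following.
We realize these surface categories by posets, with no zero relations, thanks to a poset with ten elements that we call the tripod.
We then recover the monodromy group of the local system from the derived category alone.

The posets that we build are not lattices, and their fundamental group is essential to the proof.
We do not know whether derived equivalence is decidable for lattices, and our result says nothing about any particular family such as the alt-Tamari posets.

\medskip
In Section~\ref{sec:def} we collect elementary equivalences between categories of diagrams, and the facts that we need about groups.
In Section~\ref{sec:posets} we construct the posets and the derived equivalences between them.
In Section~\ref{sec:invariant} we define a derived invariant and compute it for these posets.
In Section~\ref{sec:proof} we deduce the main result.
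The \emph{height} of a poset is the maximal length of a chain.

\begin{theorem} \label{thm:main}
Fix a finitely presented group with unsolvable word problem.
There is an algorithm that takes a word $v$ in its generators and returns two finite connected posets $X_v$ and $X'_v$, of height at most $8$, such that:
\begin{itemize}
\item if $v$ is trivial in the group, then $X_v$ and $X'_v$ are derived equivalent over every field,
\item if $v$ is not trivial, then $X_v$ and $X'_v$ are derived equivalent over no field.
\end{itemize}
In particular, over any field, derived equivalence of finite posets is undecidable.
\end{theorem}

\section{Definitions and first properties} \label{sec:def}

\subsection{Diagrams over a poset}

In order to glue categories, we work with stable $\infty$-categories \cite{ha}.
Let $\cE$ be one.
We write $\cE^X$ for the category of functors from a finite poset $X$ to $\cE$, which we call \emph{diagrams}.
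For $\cE=\Perf(\kk)$, its homotopy category is the bounded derived category of representations of $X$.
The cone of a morphism $u\to v$ is written $v/u$.
All our functors are built from restrictions, Kan extensions and cones.
They therefore commute with exact functors applied to $\cE$, and they are $\kk$-linear when $\cE=\Perf(\kk)$.

We use three standard facts, see \cite[\S4.3.2]{htt} and \cite[\S A.8]{ha}.
\begin{itemize}
\item[(G1)] If $X$ is the union of two lower sets $X_1$ and $X_2$, then every chain lies in one of them, and $\cE^X\simeq\cE^{X_1}\times_{\cE^{X_1\cap X_2}}\cE^{X_2}$.
\item[(G2)] For $A\subset X$, restriction identifies the diagrams that are left (resp.\ right) Kan extended from $A$ with $\cE^A$.
\item[(G3)] Let $A$ be a lower set of $X$, with complement $B$.
A diagram on $X$ amounts to diagrams $V$ on $A$ and $W$ on $B$, with a morphism from $y\mapsto\colim_{x\in A,\,x\le y}V(x)$ to $W$.
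Equivalently, the last datum is a morphism from $V$ to $x\mapsto\lim_{y\in B,\,y\ge x}W(y)$.
\end{itemize}

The next lemma is a form of the reflection functors of \cite{bgp}, see also \cite{gs}.

\begin{lemma} \label{lem:reflection}
Let $p<q<s$ and $p<q'<s$ in $X$, with $q$ and $q'$ incomparable.
Suppose that
\begin{align*}
X_{\le q}\cup X_{\le q'}&=X_{<s}, & X_{\le q}\cap X_{\le q'}&=X_{\le p},\\
X_{\ge q}\cup X_{\ge q'}&=X_{>p}, & X_{\ge q}\cap X_{\ge q'}&=X_{\ge s}.
\end{align*}
Then restriction identifies the diagrams on $X$ that are bicartesian on the square $\{p,q,q',s\}$ with $\cE^{X\setminus s}$, and also with $\cE^{X\setminus p}$.
\end{lemma}

\begin{proof}
The colimit of $V$ over $X_{<s}$ is $V(q)\sqcup_{V(p)}V(q')$, and its limit over $X_{>p}$ is $V(q)\times_{V(s)}V(q')$.
Thus $V$ is left Kan extended from $X\setminus s$ exactly when the square is cocartesian, and right Kan extended from $X\setminus p$ exactly when it is cartesian.
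These conditions agree since $\cE$ is stable, and (G2) applies.
\end{proof}

We will also use Ladkani's flip-flop \cite{ladkani-universal}.

\begin{lemma} \label{lem:flipflop}
Let $f\colon A\to B$ be order-preserving.
Let $X_-$ be $A\sqcup B$ with the additional relations $a<b$ for $f(a)\le b$, and let $X_+$ be $A\sqcup B$ with the additional relations $b<a$ for $b\le f(a)$.
There is an equivalence $\cE^{X_-}\simeq\cE^{X_+}$ that keeps the values on $B$ and replaces $V(a)$ by $V(f(a))/V(a)$.
\end{lemma}

\begin{proof}
By (G3), a diagram on $X_-$ is a diagram $W$ on $B$ with a morphism to $f^*W$ in $\cE^A$.
A diagram on $X_+$ is a diagram $W$ on $B$ with a morphism from $f^*W$.
Cone and fibre exchange these data.
\end{proof}

\subsection{Zigzags and polygons}

Let $\cD$ be a stable $\infty$-category.
A \emph{zigzag} of type $(p,q)$ is a sequence $V_0,\dots,V_{p+q}$ of objects of $\cD$, with one arrow between any two consecutive objects, such that $p$ arrows go forward and $q$ go backward.
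Its \emph{ends} are $s(V)=V_0$ and $t(V)=V_{p+q}$.
The cones of its arrows, read from left to right, give a list of $p$ \emph{forward cones} and a list of $q$ \emph{backward cones}.

Lemma~\ref{lem:reflection} exchanges two consecutive arrows of opposite directions, and parallel arrows of a bicartesian square have the same cone.
Hence the category $\cZ_{p,q}$ of zigzags, together with the ends and the two lists of cones, does not depend on how forward and backward arrows are interleaved.

For an autoequivalence $\varphi$ of $\cD$, let $\cZ^\varphi_{p,q}$ be the category of zigzags $V$ equipped with an isomorphism $t(V)\simeq\varphi\, s(V)$.
The following autoequivalence plays the role of a Dehn twist.

\begin{lemma} \label{lem:twist}
There is an autoequivalence of $\cZ^\varphi_{p,q}$ that applies $\varphi$ to every forward cone and leaves every backward cone unchanged, up to natural isomorphism.
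\end{lemma}

\begin{proof}
Put the forward arrows first, so that an object reads
\[
V_0\to\dots\to V_p\leftarrow\dots\leftarrow V_{p+q}\simeq\varphi V_0 .
\]
Send it to
\[
V_p\leftarrow\dots\leftarrow V_{p+q}\simeq\varphi V_0\to\dots\to\varphi V_p .
\]
This is an equivalence onto the model of $\cZ^\varphi_{p,q}$ in which the backward arrows come first, and it acts on the cones as stated.
\end{proof}

A \emph{polygon} with $N$ sides is a chain $0=x_0\to x_1\to\dots\to x_N=0$ in $\cD$.
Its \emph{sides} are the objects $e_i(x)=x_i/x_{i-1}$ for $1\le i\le N$, which we order cyclically.
Let $\cP_N$ be the category of polygons with $N$ sides.

\begin{lemma} \label{lem:polygons}
We have the following equivalences.
\begin{enumerate}
\item $\cZ_{p,q}\simeq\cP_{p+q+2}$, and the forward cones become the sides $e_2,\dots,e_{p+1}$.
\item A polygon $x\in\cP_N$, a zigzag $V\in\cZ_{p,q}$ and an isomorphism $e_i(x)\simeq s(V)$ amount to a polygon with $N+p+q$ sides.
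Its sides are those of $x$, with $e_i(x)$ replaced by $p+q+1$ consecutive sides, of which the $(p+1)$-st is $t(V)$.
\item Let $a<b$.
A polygon $x\in\cP_N$ amounts to a polygon $x^\circ$ in which the sides $a,\dots,b$ are merged into one, a zigzag $\xi$ of type $(b-a-1,1)$, and an isomorphism between the merged side and the backward cone of $\xi$.
The forward cones of $\xi$ are $e_{a+1}(x),\dots,e_{b-1}(x)$, and
\[
s(\xi)=e_a(x),\qquad t(\xi)=e_b(x)[-1].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use two operations.
First, a chain $u_1\to\dots\to u_m\to u$ is equivalent to the chain $u\to u/u_1\to\dots\to u/u_m$, the inverse being given by fibres.
Second, a factorization $v\to v_1\to\dots\to v_m\to v'$ of a given morphism is equivalent to the chain $v_1/v\to\dots\to v_m/v\to v'/v$, the inverse being given by pullbacks.

For 1, put the forward arrows first and apply the first operation to the backward ones.
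This gives $0\to V_0\to\dots\to V_p\to V_p/V_{p+q}\to\dots\to V_p/V_{p+1}\to0$.

For 2, refining $x_{i-1}\to x_i$ into $p+q+1$ steps amounts to giving a chain $u_1\to\dots\to u_{p+q}\to u=e_i(x)$.
By both operations, this chain amounts to the zigzag
\[
u\to u/u_1\to\dots\to u/u_p\leftarrow u_{p+q}/u_p\leftarrow\dots\leftarrow u_{p+1}/u_p .
\]

For 3, let $x^\circ$ be $x$ without $x_a,\dots,x_{b-1}$.
The missing data form the chain $x_a/x_{a-1}\to\dots\to x_{b-1}/x_{a-1}\to x_b/x_{a-1}$.
We obtain $\xi$ by replacing the last arrow with the arrow coming from its fibre $e_b(x)[-1]$.
\end{proof}

\subsection{Autoequivalences of Boolean lattices} \label{sec:boolean}

Let $B_n$ be the lattice of subsets of $\{1,\dots,n\}$, so that $B_n=B_1^n$.
The category $\cE^{B_1}$ of arrows has the autoequivalence
\[
r(u\to v)=(v\to v/u),
\]
which satisfies $r^6\simeq[2]$.
We let it act on $\cE^{B_3}$ through the first factor.

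We now define a second autoequivalence of $\cE^{B_3}$.
In this paragraph $\{i,j,k\}=\{1,2,3\}$.
Let $B^+$ be obtained from $B_3$ by adding three elements $s_i$, where $s_i$ covers $\{i,j\}$ and $\{i,k\}$ and is covered by $\{1,2,3\}$.
Let $\iota\colon B_3\to B^+$ be the embedding that fixes the bottom and the top elements and satisfies $\iota(\{i\})=\{j,k\}$ and $\iota(\{j,k\})=s_i$.
Define
\begin{equation} \label{eq:h}
(hV)(S')=\colim_{S\in B_3,\ S\le\iota(S')}V(S).
\end{equation}
Each of the three squares from $\{i\}$ to $s_i$ satisfies the hypotheses of Lemma~\ref{lem:reflection}.
Moreover $B^+_{<s_i}\subset B_3$ and $B^+_{>\{i\}}\subset\iota(B_3)$.
As in the proof of that lemma, a diagram on $B^+$ is left Kan extended from $B_3$ if and only if these squares are bicartesian, if and only if it is right Kan extended from $\iota(B_3)$.
Hence $h$ is an autoequivalence.

From now on we set
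\[
Y=B_3\times B_3,\qquad \cD=\cE^Y .
\]
Let $r_1,h_1$ and $r_2,h_2$ be the autoequivalences $r,h$ acting on the first and on the second factor.
Let $\Gamma$ be the group of isomorphism classes of autoequivalences of $\cD$ that they generate.
It contains $[2]$.

Let $F$ be the free group on two letters $\alpha$ and $\beta$.
Functors acting on different factors commute, so the formulas
\[
\alpha\mapsto h^{-2},\qquad \beta\mapsto r^{-1}h^2r,
\]
applied on each factor, define a morphism $F\times F\to\Gamma$.
When $\cE=\Perf(\kk)$, a diagram has a \emph{dimension vector}, namely the list of the Euler characteristics of its values.
The group $\Gamma$ then acts on the space $\QQ^Y$ spanned by these vectors.

\begin{lemma} \label{lem:faithful}
The action of $F\times F$ on $\QQ^Y$ is faithful.
\end{lemma}

\begin{proof}
Let $U\subset\QQ^{B_3}$ be the plane of vectors that take the values $a$, $b$, $b-a$, $-a$ on the subsets of size $0,1,2,3$ respectively.
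The functor $r$ sends such a vector to the one with values $b$, $b-a$, $-a$, $-b$.
The functor $h$ sends it to the one with values $a$, $b-a$, $b-2a$, $-a$.
Thus $U$ is stable, with $r(a,b)=(b,b-a)$ and $h(a,b)=(a,b-a)$.
It follows that
\[
\alpha(a,b)=(a,2a+b),\qquad \beta(a,b)=(a+2b,b).
\]
These two matrices freely generate a free group \cite{sanov}.
If $(g,g')$ acts trivially on $U\otimes U\subset\QQ^Y$, then $g$ and $g'$ act on $U$ by scalars.
They are then central in $F$, hence trivial.
\end{proof}

\subsection{Fibre products of free groups}

Let $G=\langle\alpha,\beta\mid R_1,\dots,R_\ell\rangle$.
Following \cite{mihailova}, let
\[
M_G=\{(g,g')\in F\times F : g \text{ and } g' \text{ have the same image in } G\}.
\]
This group is generated by $(\alpha,\alpha)$, $(\beta,\beta)$ and the $(R_i,1)$.

\begin{lemma} \label{lem:mihailova}
If $M_G$ is isomorphic to $F\times F$, then $G$ is trivial.
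\end{lemma}

\begin{proof}
Let $R$ be the kernel of $F\to G$.
It is either trivial or nonabelian.
An element of $M_G$ with two nontrivial coordinates has an abelian centralizer.
The other elements lie in $R\times1$ or in $1\times R$, and these two subgroups commute.
Hence the elements with a nonabelian centralizer generate $R\times R$, and the quotient by this subgroup is $G$.
For $F\times F$, the same quotient is trivial.
\end{proof}

We use the following form of the Adian--Rabin construction.

\begin{proposition}[{\cite[Lemma 3.6]{miller}}] \label{prop:miller}
Let $G_0$ be a finitely presented group.
From a word $v$ in its generators, one can compute a finite presentation of a group $G$ on two generators, and a word $\omega$ whose normal closure is $G$, such that $G$ is trivial if and only if $v$ is trivial in $G_0$.
\end{proposition}

In the cited lemma, $\omega$ is the image of $v$, and the group is given by an explicit finite presentation together with an explicit generating pair.
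A presentation on this pair is found by enumerating consequences of the relations.

\section{Posets attached to a list of autoequivalences} \label{sec:posets}

In this section, $\cE$ is arbitrary.
Elements of $\Gamma$ are given as words in $r_1,h_1,r_2,h_2$, and the posets that we construct do not depend on $\cE$.

\subsection{Structure of the tripod}

\begin{definition}
The \emph{tripod} $T$ is the poset with elements $z$ and $a_i,b_i,c_i$ for $i\in\ZZ/3$, generated by the relations
\[
a_i<b_i<c_i<z,\qquad a_{i+1}<c_i .
\]
Its \emph{legs} are the three lower sets $\{a_i<b_i\}$.
We write $\ell_i\colon\cE^T\to\cE^{B_1}$ for the restriction to the leg of index $i$.
\end{definition}

The point of this poset is that its third leg gives access to a cone by a mere restriction.

\begin{proposition} \label{prop:tripod}
The category $\cE^T$ is equivalent to the category of zigzags of type $(3,1)$ in $\cE^{B_1}$, in such a way that $s\simeq\ell_0$, $t\simeq r\ell_2$, and the second forward cone is $r^2\ell_1$.
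\end{proposition}

\begin{proof}
We transform a diagram $V$ on $T$ in three invertible steps.

\medskip
\underline{Step 1}: Add an element $d$ that covers $b_1$ and $c_0$ and is covered by $z$.
Lemma~\ref{lem:reflection} applies to the square $\{a_1,b_1,c_0,d\}$.
We use it to remove $a_1$.

\medskip
\underline{Step 2}: In the new poset, $A=\{b_1,c_1,a_2\}$ is a lower set.
The elements outside $A$ that lie above $b_1$, $c_1$ and $a_2$ are those weakly above $d$, $z$ and $b_2$ respectively.
Lemma~\ref{lem:flipflop} replaces $A$ by three elements $b_1',c_1',a_2'$, with
\[
V(b_1')=V(d)/V(b_1),\quad V(c_1')=V(z)/V(c_1),\quad V(a_2')=V(b_2)/V(a_2).
\]
The poset is now generated by the relations
\begin{gather*}
a_0<b_0<c_0<d<z<c_1',\qquad a_0<c_2<z,\qquad b_2<c_2,\\
d<b_1'<c_1',\qquad b_2<a_2'<c_1' .
\end{gather*}

\medskip
\underline{Step 3}: Add an element $u_1$ above $a_0$ and below $d$ and $c_2$.
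Lemma~\ref{lem:reflection} applies to $\{u_1,d,c_2,z\}$, and we remove $z$.
Then add an element $u_0$ above $a_0$ and below $c_0$ and $u_1$.
The lemma applies to $\{u_0,c_0,u_1,d\}$, and we remove $d$.
We are left with the product poset
\[
\begin{array}{ccccccccc}
a_0&\to&u_0&\to&u_1&\to&c_2&\leftarrow&b_2\\
\downarrow&&\downarrow&&\downarrow&&\downarrow&&\downarrow\\
b_0&\to&c_0&\to&b_1'&\to&c_1'&\leftarrow&a_2' .
\end{array}
\]

A diagram on this poset is a zigzag of type $(3,1)$ in $\cE^{B_1}$.
Its first column is $\ell_0V$ and its last column is $r\ell_2V$.
By the last bicartesian square, its second forward cone is the arrow $V(d)/V(c_0)\to V(b_1')/V(c_0)$.
As $V(b_1')=V(d)/V(b_1)$, this is the image under $r$ of the arrow $V(b_1)\to V(d)/V(c_0)$.
By the square of Step 1, the latter arrow is $V(b_1)\to V(b_1)/V(a_1)$, that is, $r\ell_1V$.
\end{proof}

\subsection{Construction of the posets} \label{sec:construction}

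Topological terms applied to a poset refer to its order complex.
A \emph{port} of a poset is a lower set with a chosen isomorphism to $Y$.
We glue two posets by identifying some of their ports.
Each of them is a lower set of the result, so (G1) applies.

\begin{definition}
Let $\varphi\in\Gamma$.
A \emph{strip} of type $(p,q)$ for $\varphi$ is a finite contractible poset $S$ with two disjoint ports and an equivalence $\cE^S\simeq\cZ_{p,q}$, such that the restrictions to the ports satisfy $s\simeq\res_-$ and $t\simeq\varphi\res_+$.
\end{definition}

\begin{lemma} \label{lem:strips}
Given $\varphi\in\Gamma$, one can construct a strip of type $(L,L)$ for $\varphi$, of height at most $8$, for every $L$ larger than a computable bound.
\end{lemma}

\begin{proof}
Glue the second port of a strip for $\varphi$ to the first port of a strip for $\psi$.
Applying $\varphi$ to the second zigzag and concatenating, we see that this is a strip for $\varphi\psi$, and that types add up.
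Exchanging the two ports of a strip for $\varphi$ gives a strip for $\varphi^{-1}$.

Proposition~\ref{prop:tripod}, applied to $\cE^{B_5}$, shows that $T\times B_5$ is a strip of type $(3,1)$ for $r_1$.
Permuting the coordinates gives a strip for $r_2$.

Let $H$ consist of three copies $B$, $B'$, $B''$ of $B_3$, with the following additional relations.
An element $S$ of $B$ is below an element $S'$ of $B'$ when $S\subset S'$, and an element $S''$ of $B''$ is below $S'$ when $S''\le\iota(S')$.
By (G3) and \eqref{eq:h}, a diagram on $H$ is a zigzag $V\to V'\leftarrow hV''$.
Thus $H\times B_3$ and $B_3\times H$ are strips of type $(1,1)$ for $h_1$ and $h_2$.

Finally, let $\Lambda_{p,q}$ consist of two chains of lengths $p$ and $q$ with a common top element.
For $(p,q)$ equal to $(1,1)$, $(2,1)$ or $(1,2)$, the poset $\Lambda_{p,q}\times Y$ is a strip of type $(p,q)$ for the identity.

All these blocks have a greatest element and height at most $8$.
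We glue them according to the word $\varphi$.
We then add identity blocks of type $(2,1)$ or $(1,2)$ until the two entries of the type agree, and blocks of type $(1,1)$ until they reach $L$.
\end{proof}

\begin{proposition} \label{prop:hub}
Let $\mu_1,\dots,\mu_m\in\Gamma$, and let $L$ be larger than a computable bound.
One can construct a contractible poset $Z(\mu_1,\dots,\mu_m)$ of height at most $8$, with $m$ disjoint ports, whose category of diagrams is equivalent to $\cP_N$ in such a way that
\[
e_{\nu_j}\simeq\mu_j\res_j\qquad(1\le j\le m).
\]
Here $N$ and $\nu_1<\dots<\nu_m$ depend only on $m$ and $L$, and no two of the sides $\nu_j$ are cyclically adjacent.
\end{proposition}

\begin{proof}
Glue $m$ copies of the strip $T\times B_5$ end to end.
A diagram on the result is a zigzag of type $(3m,m)$, in which $r_1^{j-1}$ has been applied to the $j$-th copy.
By Proposition~\ref{prop:tripod}, its forward cone of index $3j-1$ is $r_1^{j+1}$ applied to the restriction to the unused leg of the $j$-th copy.
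By Lemma~\ref{lem:polygons}(1), these $m$ cones are pairwise nonadjacent sides of a polygon.

To the $j$-th unused leg, glue the first port of a strip of type $(L,L)$ for $r_1^{-j-1}\mu_j$, and apply $r_1^{j+1}$ to the zigzag of this strip.
The left end of this zigzag is then identified with the corresponding side, and its right end is $\mu_j$ applied to the restriction to the remaining port.
We conclude by applying Lemma~\ref{lem:polygons}(2) for each $j$.
\end{proof}

Let $g_1,\dots,g_n$ and $w$ be elements of $F\times F$, seen in $\Gamma$.
We introduce $m=n+3$ \emph{strands}, named $0'$, $*$, $0,1,\dots,n$, with \emph{labels}
\[
\lambda_{0'}=\lambda_0=\id,\qquad \lambda_*=w,\qquad \lambda_i=g_i[2]\quad(1\le i\le n).
\]

\begin{definition} \label{def:X}
Let $Z_1=Z(\lambda_{0'},\lambda_*,\lambda_0,\lambda_1,\dots,\lambda_n)$ and $Z_2=Z(\id,\dots,\id)$, each with $m$ ports.
Name these ports, in order,
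\[
0',\ *,\ 0,\ 1,\ \dots,\ n\quad\text{in } Z_1,\qquad\qquad n,\ \dots,\ 1,\ 0,\ 0',\ *\quad\text{in } Z_2 .
\]
The poset $X(g_1,\dots,g_n;w)$ is obtained from $Z_1$ and $Z_2$ by identifying the ports that have the same name.
\end{definition}

This poset depends on $L$ and on the chosen words.
Whenever we compare two such posets, we use the same value of $L$.
The poset is connected and has height at most $8$.
It has the homotopy type of a graph with two vertices joined by $m$ edges, so its fundamental group is free of rank $n+2$.

\subsection{Derived equivalences}

For any family $\lambda$ of labels in $\Gamma$, let $\cC(\lambda)$ be the category of pairs of polygons $x,y\in\cP_N$, equipped with one isomorphism
\begin{equation} \label{eq:strand}
e_{[j]}(x)\simeq\lambda_j\,e_{[j]}(y)
\end{equation}
for each strand $j$.
Here $e_{[j]}$ denotes the side that corresponds to the port named $j$, in $Z_1$ for $x$ and in $Z_2$ for $y$.
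By (G1) and Proposition~\ref{prop:hub}, the category of diagrams on $X(g_1,\dots,g_n;w)$ is $\cC(\lambda)$, for the labels chosen above.

\begin{lemma} \label{lem:relabel}
Let $a$ and $b$ be two strands such that $a$ precedes $b$ in $x$ and $b$ precedes $a$ in $y$.
Suppose that $\lambda_a=\id$ and $\lambda_b=\varphi[2]$.
For a strand $j$, let $\epsilon_j$ (resp.\ $\epsilon'_j$) be $1$ if $j$ lies strictly between $a$ and $b$ in $x$ (resp.\ in $y$), and $0$ otherwise.
Then $\cC(\lambda)\simeq\cC(\lambda')$, where
\[
\lambda'_j=\varphi^{-\epsilon_j}\,\lambda_j\,\varphi^{\epsilon'_j}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:polygons}(3) to both polygons, between the strands $a$ and $b$.
We obtain polygons $x^\circ,y^\circ$ and zigzags $\xi,\eta$ with
\[
s(\xi)=e_{[a]}(x),\quad t(\xi)=e_{[b]}(x)[-1],\quad s(\eta)=e_{[b]}(y),\quad t(\eta)=e_{[a]}(y)[-1].
\]
The isomorphism \eqref{eq:strand} for $b$ identifies $t(\xi)$ with the left end of $\varphi\eta[1]$.
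Let $\zeta$ be the concatenation of $\xi$ and $\varphi\eta[1]$.
Its right end is $\varphi\,e_{[a]}(y)$, so the isomorphism \eqref{eq:strand} for $a$ amounts to an isomorphism $t(\zeta)\simeq\varphi\,s(\zeta)$.
Thus $\xi$, $\eta$ and these two isomorphisms amount to an object $\zeta$ of a category $\cZ^\varphi_{p,2}$.

This describes $\cC(\lambda)$ as a fibre product, in which $\zeta$ is tied to the other data only through its cones.
Its two backward cones give the merged sides of $x^\circ$ and $y^\circ$.
Its forward cones give the sides of $x$ and of $y$ that lie strictly between $a$ and $b$.
For the sides of $y$ this involves the functor $\varphi[1]$, which commutes with $\varphi$.

Composing all these cone functors with the autoequivalence of Lemma~\ref{lem:twist} does not change the fibre product up to equivalence.
It leaves the merged sides unchanged and applies $\varphi$ to the sides between $a$ and $b$.
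For every other strand $j$, the isomorphism \eqref{eq:strand} is therefore replaced by an isomorphism $\varphi^{\epsilon_j}e_{[j]}(x)\simeq\lambda_j\varphi^{\epsilon'_j}e_{[j]}(y)$.
The resulting category is $\cC(\lambda')$.
\end{proof}

\begin{theorem} \label{thm:equivalence}
If $w$ belongs to the subgroup of $F\times F$ generated by $g_1,\dots,g_n$, then $X(g_1,\dots,g_n;w)$ and $X(g_1,\dots,g_n;1)$ have equivalent categories of diagrams in every stable $\infty$-category.
In particular, they are derived equivalent over every field.
\end{theorem}

\begin{proof}
Fix $1\le i\le n$.
Lemma~\ref{lem:relabel} for $(a,b)=(0',i)$ replaces $w$ by $g_i^{-1}w$, and replaces $\lambda_j$ by $g_i^{-1}\lambda_jg_i$ for $1\le j<i$.
The other labels do not change, since $\lambda_0=\id$.
The same lemma for $(a,b)=(0,i)$ has the same effect on the $\lambda_j$, but does not change the label of $*$.

The first move followed by the inverse of the second one thus replaces $w$ by $g_i^{-1}w$ and changes nothing else.
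Such steps and their inverses lead from $w$ to $1$.
\end{proof}

\section{A derived invariant from the universal cover} \label{sec:invariant}

In this section, we work over a field $\kk$.
The universal cover of the order complex of a finite connected poset $X$ is the order complex of a poset $\widetilde X$, on which $\pi_1(X)$ acts freely.
The principal upper sets of $\widetilde X$ map bijectively onto those of $X$.

For a poset $S$ whose principal upper sets are finite, let $P_x$ be the projective representation with value $\kk$ on $S_{\ge x}$ and $0$ elsewhere.
Then $\Hom(P_y,P_x)$ is $\kk$ if $x\le y$, and $0$ otherwise.
By a \emph{complex} we mean a bounded complex of finite sums of the $P_x$.
Its differential is a matrix of scalars.
It is \emph{rigid} if $\Hom(C,C[1])=0$ in the homotopy category.

An order-preserving map $f$ sends a complex $C$ to a complex $f_!C$, by replacing $P_x$ with $P_{f(x)}$ and keeping the matrix.
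If $f$ is a Galois covering with group $\Pi$, then
\begin{equation} \label{eq:cover}
\Hom(f_!C,f_!C'[i])=\bigoplus_{\gamma\in\Pi}\Hom(\gamma C,C'[i]),
\end{equation}
as one checks on the $P_x$.

Let $K(S)$ be the space of finitely supported functions $S\to\QQ$, with the \emph{Euler form}
\[
\langle u,v\rangle=\sum_{x\le y}\mu(x,y)\,u(x)\,v(y),
\]
where $\mu$ is the Möbius function.
The dimension vectors $[P_x]$ form a basis of $K(S)$, and $\langle[P_x],v\rangle=v(x)$.
Hence $\langle[C],[C']\rangle=\sum_i(-1)^i\dim\Hom(C,C'[i])$, and $v$ is determined by the linear form $\langle\,\cdot\,,v\rangle$.

\subsection{Lifting of rigid complexes}

\begin{lemma} \label{lem:cyclic}
Suppose that $\kk$ is algebraically closed.
Let $S$ be a finite poset and $f\colon\widehat S\to S$ a Galois covering with group $\ZZ$.
Every rigid complex $C$ on $S$ is isomorphic, as a complex, to $f_!\widehat C$ for a rigid complex $\widehat C$.
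\end{lemma}

\begin{proof}
Write $\widehat S=S\times\ZZ$, where $(x,i)\le(y,j)$ if and only if $x\le y$ and $j-i=\delta(x,y)$.
The function $\delta$ is additive along chains.

Fix the summands $P_{x_1},\dots,P_{x_l}$ of $C$ and their degrees.
Let $\mathcal V$ be the scheme of differentials on this graded representation, and let $A$ be its group of automorphisms, which is connected.
At the differential $d$ of $C$, the tangent space of $\mathcal V$ consists of the endomorphisms of degree $1$ that are cocycles.
The tangent space of the orbit $A\cdot d$ contains the coboundaries.
As $C$ is rigid, this orbit is open.

The group $\kk^*$ acts on $\mathcal V$ and on $A$: the element $\tau$ multiplies a matrix entry $P_y\to P_x$ by $\tau^{\delta(x,y)}$.
The elements $\tau$ with $\tau\cdot d\in A\cdot d$ form an open subgroup of $\kk^*$, hence all of $\kk^*$.
The stabilizer of $d$ in $A\rtimes\kk^*$ therefore maps onto $\kk^*$, and so does a maximal torus of this stabilizer \cite[11.14]{borel}.
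The diagonal matrices and $\kk^*$ form a maximal torus of $A\rtimes\kk^*$.
After moving $d$ in its orbit, we may assume that this torus contains the previous one.

There are then integers $c>0$ and $c_1,\dots,c_l$ such that $c\,\delta(x_i,x_j)=c_j-c_i$ whenever $d$ has a nonzero entry $P_{x_j}\to P_{x_i}$.
On each connected component of the graph of nonzero entries, the $c_i$ are congruent modulo $c$.
After a translation on each component, they are multiples of $c$.
The matrix $d$ then defines a complex $\widehat C$ with summands $P_{(x_i,\,c_i/c)}$.
It is rigid by \eqref{eq:cover}.
\end{proof}

\begin{lemma} \label{lem:lift}
Suppose that $\kk$ is algebraically closed.
Let $X$ be a finite connected poset with a free fundamental group.
Every rigid complex $C$ on $X$ that is indecomposable as a complex comes from a complex on $\widetilde X$.
\end{lemma}

\begin{proof}
Consider the triples $(S,f,C')$, where $f\colon S\to X$ is a map of finite posets and $C'$ is a rigid complex on $S$, such that $f_!C'\cong C$ as complexes and every $P_x$ with $x\in S$ occurs in $C'$.
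Such triples exist, since we may take for $S$ the subposet of elements that occur in $C$.
The size of $S$ is at most the number of summands of $C$.
Choose a triple with $S$ as large as possible and, subject to this, with as few relations as possible.
As $C$ is indecomposable, $S$ is connected.

Suppose that the image of $\pi_1(S)$ in $\pi_1(X)$ is not trivial.
This image is free, so $\pi_1(S)$ maps onto $\ZZ$.
Let $\widehat S$ be the corresponding connected covering, and lift $C'$ to it by Lemma~\ref{lem:cyclic}.
Let $S'\subset\widehat S$ be the subposet of elements that occur in the lift.
This gives another triple, and the map $S'\to S$ is surjective.
By the choice of $S$, this map is bijective, and then an isomorphism.
Thus the covering $\widehat S\to S$ has a section, which is impossible.

The image is therefore trivial, and $f$ lifts to a map $\widetilde f\colon S\to\widetilde X$.
The complex $\widetilde f_!C'$ is the required lift.
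\end{proof}

\subsection{Invariance of the Euler form}

\begin{theorem} \label{thm:invariance}
Let $X$ and $X'$ be finite connected posets with free fundamental groups $\Pi$ and $\Pi'$.
If they are derived equivalent over some field, then there are an isomorphism $\theta\colon\Pi'\to\Pi$ and a $\theta$-equivariant linear isomorphism $K(\widetilde{X'})\to K(\widetilde X)$ that preserves the Euler forms.
\end{theorem}

\begin{proof}
For $y\in X'$, let $C_y$ be a complex on $X$ that corresponds to $P_y$.
These complexes generate the derived category, and have the same morphisms and compositions as the $P_y$.
These properties survive an extension of scalars, so we may assume that $\kk$ is algebraically closed.
Once its contractible summands are removed, $C_y$ is rigid and indecomposable.
Let $\widetilde C_y$ be a lift given by Lemma~\ref{lem:lift}.

By \eqref{eq:cover}, for $y\le y'$ there is a unique $\gamma_{yy'}\in\Pi$ with $\Hom(\gamma_{yy'}\widetilde C_{y'},\widetilde C_y)\neq0$.
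Compositions of nonzero morphisms between the $C_y$ are nonzero, so $\gamma_{yy'}\gamma_{y'y''}=\gamma_{yy''}$.
We order $W=\Pi\times X'$ by letting $(\gamma,y)\le(\gamma',y')$ when $y\le y'$ and $\gamma'=\gamma\gamma_{yy'}$.
This is a Galois covering of $X'$ with group $\Pi$, and \eqref{eq:cover} gives
\begin{equation} \label{eq:homs}
\Hom(\gamma'\widetilde C_{y'},\gamma\widetilde C_y[i])=
\begin{cases}\kk&\text{if } i=0 \text{ and } (\gamma,y)\le(\gamma',y'),\\ 0&\text{otherwise.}\end{cases}
\end{equation}

We claim that the $\gamma\widetilde C_y$ generate the homotopy category of complexes on $\widetilde X$ as a thick subcategory.
The push-down to $X$ extends to the unbounded derived category of all representations of $\widetilde X$, as the direct sum over the fibres.
It sends no nonzero object to zero, and \eqref{eq:cover} remains valid for an arbitrary second argument.
An object that is right orthogonal to all shifts of the $\gamma\widetilde C_y$ therefore has zero push-down, and is zero.
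The $\gamma\widetilde C_y$ are thus compact generators, and the thick closure of a set of compact generators contains all compact objects \cite[Lemma 2.2]{neeman}.
This proves the claim.

If $W$ were not connected, \eqref{eq:homs} would split this homotopy category into two nonzero orthogonal factors.
Each $P_x$ would lie in one factor, and all in the same one because $\widetilde X$ is connected.
This is absurd, so $W$ is connected and its monodromy $\theta\colon\Pi'\to\Pi$ is surjective.
By symmetry there is also a surjection $\Pi\to\Pi'$.
Finitely generated free groups are Hopfian, so $\theta$ is an isomorphism and $W$ is the universal cover of $X'$.

The linear map $[P_{(\gamma,y)}]\mapsto[\gamma\widetilde C_y]$ is equivariant.
It preserves the Euler forms by \eqref{eq:homs}, so it is injective.
By \eqref{eq:homs} again, any finite set of the $\gamma\widetilde C_y$ is an exceptional collection, so the triangulated subcategory that it generates is closed under direct summands.
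The claim then shows that our map is surjective.
\end{proof}

\subsection{Computation of the invariant}

Let $X=X(g_1,\dots,g_n;w)$ and $\Pi=\pi_1(X)$, and take $\cE=\Perf(\kk)$.
The group $\Gamma$ acts on $K(Y)=\QQ^Y$ by isometries, and $[2]$ acts trivially.

We start with a single polygon.
Its class is determined by the dimension vectors $u_1,\dots,u_N\in K(Y)$ of its sides, which are subject only to the relation $\sum_iu_i=0$.
The Möbius function of a chain shows that the Euler form of two polygons is $\sum_i\langle[x_i]-[x_{i-1}],[x'_i]\rangle$.
In terms of the sides, this reads
\begin{equation} \label{eq:polygonform}
\langle u,v\rangle=\sum_{i\ge j}\langle u_i,v_j\rangle .
\end{equation}
In this sum, the terms with $j=1$ add up to zero, and so do the terms with $i=N$.
Hence the formula does not change when the index $1$ is moved to the last position.
It only depends on the cyclic order of the sides.

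The poset $\widetilde X$ is a union of copies of $Z_1$ and $Z_2$, glued along ports according to an $m$-regular tree.
We attach to each copy the $N$ sides of its polygon.
A side is \emph{free} if it does not correspond to a port.
Let $E$ be the set of free sides of all the copies.

When two polygons are glued along a side, their other sides inherit a cyclic order: those of the first polygon, starting after the common side, and then those of the second one, starting after the common side.
Repeating this gives a cyclic order on $E$.
No two glued sides of a polygon are adjacent, so every $e\in E$ has an immediate predecessor and an immediate successor $\sigma(e)$.
The group $\Pi$ acts freely on $E$ and commutes with the bijection $\sigma$.
A finite orbit of $\sigma$ would be the whole of $E$, so all orbits of $\sigma$ are infinite.

\begin{proposition} \label{prop:form}
The space $K(\widetilde X)$ can be identified with the space of finitely supported families $(u_e)_{e\in E}$ in $K(Y)$ with $\sum_eu_e=0$.
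The Euler form is given by \eqref{eq:polygonform}, for any linear order on $E$ that induces the cyclic order.
The action of $\Pi$ is given by
\[
(\gamma u)_{\gamma e}=\rho(\gamma)\,u_e ,
\]
where $\rho\colon\Pi\to\GL(K(Y))$ is a representation whose image is generated by the images of $g_1,\dots,g_n$ and $w$.
\end{proposition}

\begin{proof}
An element of $K(\widetilde X)$ consists of one class of polygon for each vertex of the tree, almost all zero.
Along an edge that lifts the strand $j$, the two glued sides satisfy $u=\lambda_ju'$, where $u$ belongs to the copy of $Z_1$.

We choose an isometry $\tau_p$ of $K(Y)$ for each vertex $p$ of the tree.
It is the identity at one copy of $Z_1$, and it satisfies $\tau_{p'}=-\tau_p\lambda_j$ for every edge that lifts $j$ and joins a copy $p$ of $Z_1$ to a copy $p'$ of $Z_2$.
After applying $\tau_p$ to all sides at $p$, the gluing conditions say that glued sides have opposite vectors.
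The vectors of the free sides then have sum zero.
Conversely, any such family extends in a unique way, by summing over the two halves of the tree determined by each edge.

For $\gamma\in\Pi$, the isometry $\rho(\gamma)=\tau_{\gamma p}\tau_p^{-1}$ does not depend on $p$.
This defines a representation, and gives the stated action.
Its image is generated by the products $\lambda_j\lambda_0^{-1}$, that is, by $g_1,\dots,g_n$ and $w$.

Every interval of $\widetilde X$ lies in a copy of $Z_1$ or $Z_2$.
The Euler form is therefore the sum of the forms of these copies, minus the forms of the ports.
Consider two polygons with sides $(u_1,\dots,u_N)$ and $(u'_1,\dots,u'_{N'})$, glued by $u_N=-u'_1$, and a second pair $(v,v')$ of the same kind.
We have
\[
\langle u,v\rangle+\langle u',v'\rangle-\langle u'_1,v'_1\rangle
=\sum_{N>i\ge j}\langle u_i,v_j\rangle+\sum_{i\ge j>1}\langle u'_i,v'_j\rangle+\sum_{i>1,\ j<N}\langle u'_i,v_j\rangle .
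\]
This is \eqref{eq:polygonform} for the list $(u_1,\dots,u_{N-1},u'_2,\dots,u'_{N'})$.
The result follows by induction over finite subtrees.
\end{proof}

\begin{proposition} \label{prop:recover}
There is a unique linear map $\Phi$ of $K(\widetilde X)$ such that $\langle u,v\rangle=\langle v,\Phi u\rangle$ for all $u$ and $v$.
The cokernel of $\Phi^6-1$ has a largest finite-dimensional $\Pi$-submodule, and this submodule is isomorphic to $\rho$.
\end{proposition}

\begin{proof}
Uniqueness holds because $\Phi u$ is determined by $\langle\,\cdot\,,\Phi u\rangle$.
On $K(B_1)$, the map with the analogous property is $(a,b)\mapsto(b,b-a)$, which has order $6$.
Its sixth tensor power $\Phi_Y$ has this property on $K(Y)$, and $\Phi_Y^6=1$.

Set $(\Phi u)_{\sigma(e)}=-\Phi_Yu_e$.
Given $u$, we cut the cyclic order so that $e<\sigma(e)$ whenever $u_e\ne0$.
Since $v$ has sum zero,
\[
\langle v,\Phi u\rangle=-\sum_{e'>e}\langle u_e,v_{e'}\rangle=\sum_{e'\le e}\langle u_e,v_{e'}\rangle=\langle u,v\rangle .
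\]
Thus $\Phi$ exists, and $\Phi^6$ is the permutation of coordinates given by $\sigma^6$.

Write $K=K(\widetilde X)$, and let $K^+$ be the space of all finitely supported families $(u_e)_{e\in E}$, with the action of $\Pi$ given by the same formula.
The sum of the coordinates identifies $K^+/K$ with $\rho$.
The equivariant map $\partial=\sigma^6-1$ sends $K^+$ into $K$.
It is injective because the orbits of $\sigma$ are infinite.
We obtain an exact sequence of $\Pi$-modules
\[
0\longrightarrow K^+/K\xrightarrow{\ \partial\ }K/\partial K\longrightarrow K^+/\partial K^+ .
\]

It remains to show that the last term has no nonzero finite-dimensional submodule.
This term consists of the finitely supported families indexed by the orbits of $\sigma^6$.
The stabilizer in $\Pi$ of such an orbit acts on it freely by translations, so it is cyclic.
It has infinite index, since $\Pi$ is free of rank at least $2$.
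The union of the supports of the elements of a finite-dimensional submodule is a finite $\Pi$-stable set of orbits, and must therefore be empty.
\end{proof}

\begin{theorem} \label{thm:obstruction}
If $X(g_1,\dots,g_n;w)$ and $X(g_1,\dots,g_n;w')$ are derived equivalent over some field, then the subgroups $\langle g_1,\dots,g_n,w\rangle$ and $\langle g_1,\dots,g_n,w'\rangle$ of $F\times F$ are isomorphic.
\end{theorem}

\begin{proof}
The isometry given by Theorem~\ref{thm:invariance} commutes with $\Phi$, by uniqueness.
By Proposition~\ref{prop:recover}, the representation $\rho'$ of the second poset is isomorphic to $\rho\circ\theta$.
Their images are therefore isomorphic.
By Proposition~\ref{prop:form} and Lemma~\ref{lem:faithful}, these images are isomorphic to the two subgroups.
\end{proof}

\section{Undecidability of derived equivalence} \label{sec:proof}

\subsection{Proof of the main theorem}

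\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $v$, we compute $G=\langle\alpha,\beta\mid R_1,\dots,R_\ell\rangle$ and $\omega\in F$ as in Proposition~\ref{prop:miller}.
Let $g_1,\dots,g_n$ be the generators $(\alpha,\alpha)$, $(\beta,\beta)$, $(R_1,1),\dots,(R_\ell,1)$ of $M_G$, and let $w=(\omega,1)$.
We return the two posets
\[
X_v=X(g_1,\dots,g_n;w),\qquad X'_v=X(g_1,\dots,g_n;1),
\]
built with a common value of $L$.
All steps of Section~\ref{sec:construction} are effective.

Suppose that $v$ is trivial.
Then $G$ is trivial, so $M_G=F\times F$ contains $w$.
By Theorem~\ref{thm:equivalence}, the two posets are derived equivalent over every field.

Suppose conversely that they are derived equivalent over some field.
The group generated by $M_G$ and $w$ is the fibre product attached to the quotient of $G$ by the normal closure of $\omega$.
This quotient is trivial, so the group is $F\times F$.
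By Theorem~\ref{thm:obstruction}, $M_G$ is isomorphic to $F\times F$.
By Lemma~\ref{lem:mihailova}, $G$ is trivial, and hence so is $v$.

Finally, finitely presented groups with unsolvable word problem exist by the theorem of Novikov and Boone, see \cite{miller}.
\end{proof}

\subsection{Consequences}

Incidence algebras have finite global dimension, so we obtain the following at once.

\begin{corollary}
Over any field, derived equivalence of finite-dimensional algebras is undecidable.
This remains true for algebras of finite global dimension given by structure constants equal to $0$ or $1$.
\end{corollary}

The theorem also rules out the two kinds of general criteria mentioned in the introduction.

\begin{corollary}
Fix a field $\kk$.
\begin{enumerate}
\item Let $I$ be a computable function from finite posets to integers that is invariant under derived equivalence over $\kk$.
There are two posets with the same value of $I$ that are derived equivalent over no field.
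\item Let $\sim$ be a decidable relation on isomorphism classes of finite posets that implies derived equivalence over $\kk$, for instance the relation of differing by a flip-flop.
There are two posets that are derived equivalent over every field, but are not related by the equivalence relation generated by $\sim$.
\end{enumerate}
\end{corollary}

\begin{proof}
If the first statement failed, comparing $I(X_v)$ and $I(X'_v)$ would decide whether $v$ is trivial.

Derived equivalent posets have the same number of elements, namely the rank of the Grothendieck group.
There are finitely many posets of each size, so the equivalence relation generated by $\sim$ is decidable.
If the second statement failed, testing this relation on $X_v$ and $X'_v$ would again decide whether $v$ is trivial.
\end{proof}

\appendix

\section{Table}

We list the blocks from which all our posets are glued, up to permuting coordinates and exchanging ports.
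The last column gives the action on the plane $U$ of Lemma~\ref{lem:faithful}.

\begin{center}
\begin{tabular}{c|ccccc}
Block & Elements & Height & Type & Functor & Image of $(a,b)$\\ \hline
$T\times B_5$ & $320$ & $8$ & $(3,1)$ & $r$ & $(b,\,b-a)$\\
$H\times B_3$ & $192$ & $8$ & $(1,1)$ & $h$ & $(a,\,b-a)$\\
$\Lambda_{1,1}\times B_6$ & $192$ & $7$ & $(1,1)$ & $\id$ & $(a,\,b)$\\
$\Lambda_{2,1}\times B_6$ & $256$ & $8$ & $(2,1)$ & $\id$ & $(a,\,b)$
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{aps} C.~Amiot, P.-G. Plamondon and S.~Schroll. A complete derived invariant for gentle algebras via winding numbers and Arf invariants. \emph{Selecta Math.} 29, 2023.

\bibitem{asashiba} H.~Asashiba. A covering technique for derived equivalence. \emph{J. Algebra} 191, 1997.

\bibitem{bgp} I.~N. Bernstein, I.~M. Gelfand and V.~A. Ponomarev. Coxeter functors and Gabriel's theorem. \emph{Russian Math. Surveys} 28, 1973.

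\bibitem{borel} A.~Borel. \emph{Linear Algebraic Groups}. Second edition, Springer, 1991.

\bibitem{chapoton} F.~Chapoton. On the categories of modules over the Tamari posets. In \emph{Associahedra, Tamari Lattices and Related Structures}, Progr. Math. 299, Birkhäuser, 2012.

\bibitem{cheneviere} C.~Chenevière. Linear intervals in the Tamari and the Dyck lattices and in the alt-Tamari posets. arXiv:2209.00418, 2022.

\bibitem{dk} T.~Dyckerhoff and M.~Kapranov. Triangulated surfaces in triangulated categories. \emph{J. Eur. Math. Soc.} 20, 2018.

\bibitem{goguet} M.~Goguet. Derived equivalence of posets of torsion classes. arXiv:2606.21239, 2026.

\bibitem{gs} M.~Groth and J.~\v{S}\v{t}ov\'{\i}\v{c}ek. Abstract representation theory of Dynkin quivers of type $A$. \emph{Adv. Math.} 293, 2016.

\bibitem{hkk} F.~Haiden, L.~Katzarkov and M.~Kontsevich. Flat surfaces and stability structures. \emph{Publ. Math. IHÉS} 126, 2017.

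\bibitem{howie} J.~Howie. On pairs of 2-complexes and systems of equations over groups. \emph{J. Reine Angew. Math.} 324, 1981.

\bibitem{hzs} B.~Huisgen-Zimmermann and M.~Saorín. Geometry of chain complexes and outer automorphisms under derived equivalence. \emph{Trans. Amer. Math. Soc.} 353, 2001.

\bibitem{ks} M.~Kapranov and V.~Schechtman. Perverse schobers. arXiv:1411.2772, 2014.

\bibitem{ladkani-universal} S.~Ladkani. Universal derived equivalences of posets. arXiv:0705.0946, 2007.

\bibitem{ladkani-tilting} S.~Ladkani. Universal derived equivalences of posets of tilting modules. arXiv:0708.1287, 2007.

\bibitem{ladkani-cluster} S.~Ladkani. Universal derived equivalences of posets of cluster tilting objects. arXiv:0710.2860, 2007.

\bibitem{ladkani-sheaves} S.~Ladkani. On derived equivalences of categories of sheaves over finite posets. \emph{J. Pure Appl. Algebra} 212, 2008.

\bibitem{lemeur} P.~Le~Meur. Topological invariants of piecewise hereditary algebras. \emph{Trans. Amer. Math. Soc.} 363, 2011.

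\bibitem{lt} E.~Liberman and M.~Teicher. The Hurwitz equivalence problem is undecidable. arXiv:math/0511153, 2005.

\bibitem{htt} J.~Lurie. \emph{Higher Topos Theory}. Princeton University Press, 2009.

\bibitem{ha} J.~Lurie. \emph{Higher Algebra}. 2017.

\bibitem{mihailova} K.~A. Mihailova. The occurrence problem for direct products of groups. \emph{Dokl. Akad. Nauk SSSR} 119, 1958.

\bibitem{miller} C.~F. Miller III. Decision problems for groups: survey and reflections. In \emph{Algorithms and Classification in Combinatorial Group Theory}, MSRI Publ. 23, Springer, 1992.

\bibitem{neeman} A.~Neeman. The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel. \emph{Ann. Sci. École Norm. Sup.} 25, 1992.

\bibitem{ops} S.~Opper, P.-G. Plamondon and S.~Schroll. A geometric model for the derived category of gentle algebras. arXiv:1801.09659, 2018.

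\bibitem{pan} S.~Pan. Relative tilting, interlacing categories and rational Dyck posets. arXiv:2608.06696, 2026.

\bibitem{rouquier} R.~Rouquier. Automorphismes, graduations et catégories triangulées. \emph{J. Inst. Math. Jussieu} 10, 2011.

\bibitem{sanov} I.~N. Sanov. A property of a representation of a free group. \emph{Dokl. Akad. Nauk SSSR} 57, 1947.

\end{thebibliography}

\end{document}
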